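\documentclass{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\dfc}{def}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
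\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\Ht}{\widetilde{H}}
\newcommand{\Mb}{\overline{M}}
\newcommand{\rb}{\overline{r}}
\newcommand{\sh}{\mathsf{h}}
\newcommand{\sx}{\mathsf{x}}
\newcommand{\br}[1]{[\![#1]\!]}
\newcommand{\smat}[1]{\left(\begin{smallmatrix}#1\end{smallmatrix}\right)}

\title{Finite length for $\GL_2$: a uniform bound, beyond genericity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K$ be any $p$-adic field, of degree $d$ over $\Q_p$. We prove that every Hecke eigenspace in the mod $p$ cohomology of a tower of Shimura curves, Eisenstein or not, has finite length as a representation of $\GL_2(K)$. The length is at most $C^d$ times the size of the cohomology at pro-$p$ Iwahori level, where $C$ is an absolute constant. The same holds for the subspace fixed by wild inertia and by the pro-$p$ part of the centre. Finite length was known for $p>2$ and absolutely irreducible Galois representations, and a bound was known for $K$ unramified under genericity assumptions.
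\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Main results}

Let $p$ be any prime, $F$ a totally real field, $v$ a place of $F$ above $p$, and $D$ a quaternion algebra over $F$ that splits at $v$ and at exactly one real place. Put $K:=F_v$ and $d:=[K:\Q_p]$. A compact open subgroup $V^v$ of $(D\otimes_F\mathbb{A}_F^{\infty,v})^\times$ determines a tower of Shimura curves $X_{V^vV_v}$, indexed by the compact open subgroups $V_v$ of $\GL_2(K)$. For a large enough finite field $\F$ of characteristic $p$, the space
\begin{equation}\label{eq:H}
\Ht:=\varinjlim_{V_v}H^1_{\text{\'et}}(X_{V^vV_v}\times_F\overline F,\F)
\end{equation}
has commuting actions of $\GL_2(K)$, of $\Gal(\overline F/F)$, and of the algebra $\mathbb T$ of Hecke operators at the good places. We are concerned with the eigenspaces $\Ht[\fm]$, for $\fm$ a maximal ideal of $\mathbb T$, and with the representations
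\begin{equation}\label{eq:pi}
\pi(V^v):=\Hom_{\Gal(\overline F/F)}(\rb,\Ht),
\end{equation}
for $\rb\colon\Gal(\overline F/F)\to\GL_2(\F)$ continuous and absolutely irreducible. The latter embeds in the eigenspace of the maximal ideal $\fm_{\rb}$ attached to $\rb$.

There are two approaches to the finite length of these representations when $K\neq\Q_p$. The first is due to Breuil, Herzig, Hu, Morra and Schraen \cite{BHHMS}, and Bertoletti \cite{Ber1,Ber2} freed it from a multiplicity one assumption. It needs $K$ to be unramified, the Taylor--Wiles hypothesis, smoothness of the deformation rings at the bad places away from $p$, and a genericity condition at $v$ which forces $p>4d$. In exchange it is quantitative: $\pi(V^v)$ is built from finitely many pieces of length at most $r(d+1)$, where $r$ is the multiplicity of a Serre weight in the socle of the piece.

The second approach is due to Dotto, Le, Le Hung and Morra \cite{DLLM}. It rests on work of Sorgdrager \cite{Sor,SorT} and Zhao \cite{Zhao}; see also Timmins \cite{Tim} for $d=2$. It shows that $\Ht[\fm_{\rb}]$ has finite length for every $K$, provided that $p>2$ and that $\rb$ is absolutely irreducible. It gives no bound on the length, as its starting point is that an unspecified power of a ``Casimir ideal'' kills a graded module.

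We remove the remaining hypotheses, and we bound the length in all cases, with a constant that does not depend on $p$. Let $I_1\subseteq\GL_2(\cO_K)$ be the pro-$p$ Iwahori subgroup, let $Z_1$ be its centre, and let $c$ be the number of geometric connected components of $X_{V^vI_1}$.

\begin{theorem}[Theorem \ref{thm:global}(i), Corollary \ref{cor:global}]\label{thm:A}
For every maximal ideal $\fm$ of $\mathbb T$ we have
\[
\lg_{\GL_2(K)}\Ht[\fm]\le 2^{25d}\big(\dim_\F\Ht_\fm^{I_1}+c\big).
\]
For every absolutely irreducible $\rb$ we have $\lg_{\GL_2(K)}\pi(V^v)\le 2^{25d}\dim_\F\Ht_{\fm_{\rb}}^{I_1}$.
\end{theorem}

Here $p$ may be $2$, the field $K$ may be wildly ramified, and $\fm$ may be Eisenstein. The right-hand sides are finite because $\Ht$ is admissible. They are classical quantities: if $V^v$ is small enough, then $\Ht_{\fm_{\rb}}^{I_1}$ is the localisation at $\fm_{\rb}$ of the cohomology of the single curve $X_{V^vI_1}$. We prove the same bound for definite quaternion algebras.

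Our second theorem shows that neither the Hecke operators nor the global Galois group are needed to cut out a representation of finite length. For a finite extension $L$ of $K$, let $P_L\subseteq\Gal(\overline K/L)$ be the wild inertia subgroup.

\begin{theorem}[Theorem \ref{thm:global}(ii), Corollary \ref{cor:global}]\label{thm:B}
If $p^n$ lies in the different of $L/K$, then
\[
\lg_{\GL_2(K)}\Ht^{P_L\times Z_1}\le 2^{25d}p^{2dn}\big(\dim_\F\Ht^{I_1}+c\big).
\]
Consequently, a subrepresentation of $\Ht$ with a central character has finite length if and only if some open subgroup of $P_K$ acts trivially on it.
\end{theorem}

For $L=K$ we can take $n=0$. The part of $\Ht^{Z_1}$ that is tame for the Galois action then has its length bounded in terms of the cohomology at tame level.

We do not claim that the constant is optimal. Where the bound $r(d+1)$ of \cite{BHHMS,Ber1,Ber2} applies, it is much better than ours: it is linear in $d$, and it involves the eigenspace rather than the generalised eigenspace. We have not been able to prove a bound of that quality in general.

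\subsection{Outline of the article}

Most of the argument is local. In Section \ref{sec:prelim} we list three hypotheses on an Iwasawa module $M$ with an action of a ``Hecke algebra'' $A$ that carries a Galois pseudorepresentation. The essential one says that the Casimir elements act through the discriminant of the Sen polynomial, as in \cite{DPS}.

In Section \ref{sec:rank} we show that the reduction $\Mb$ is finitely generated over a power series ring in $3d$ variables, and we bound its rank. Of these variables, $2d$ are Hecke operators and $d$ come from a ramified torus. The use of the symbols of the Casimir elements for a weighted filtration is taken from \cite{Sor}, and the use of the ramified torus from \cite{Zhao}. What we add is to give the Hecke operators an explicit weight in the filtration. The weight is dictated by an estimate for the Sen weights of a representation on which wild inertia is trivial modulo a very small power of $p$ (Proposition \ref{prop:Sen}). The error term in this estimate is $O(1/p)$, and this is why $p$ disappears from Theorem \ref{thm:A}.

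In Section \ref{sec:length} we pass from ranks to lengths. As in \cite{DLLM}, each infinite-dimensional constituent contributes to the rank over the torus. Finite-dimensional constituents do not, and we count them by means of local cohomology.

In Section \ref{sec:global} we check the three hypotheses for completed homology, which is not projective at Eisenstein ideals, and deduce the two theorems.

\section{Preliminaries}\label{sec:prelim}

Let $\varpi$ be a uniformiser of $K$, and write $d=ef$, with $e$ the ramification index. On any normed $\Q_p$-vector space we put $\val:=-\log_p\|\cdot\|$, so that $\val(p)=1$. We fix a finite extension $E$ of $\Q_p$ containing all conjugates of $K(\sqrt\varpi)$, with integers $\cO$, uniformiser $\varpi_E$ and residue field $\F$. A bar denotes reduction modulo $\varpi_E$. Extending scalars can only increase lengths, so we are free to enlarge $E$. The $p$-adic cyclotomic character is denoted by $\chi$.

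For a finite extension $L$ of $\Q_p$, with different $\mathcal D_L$ and ramification index $e_L$, put $\fd_L:=\val(\mathcal D_L)+1/e_L-1$. The usual formula for the trace of a fractional ideal gives, for $L'/L$ finite,
\begin{equation}\label{eq:trace}
\min_{x\in L'^\times}\big(\val(\Tr_{L'/L}x)-\val(x)\big)=\fd_{L'}-\fd_L .
\end{equation}
This number is nonnegative, it vanishes if $L'/L$ is tame, and it is at most the valuation of the different of $L'/L$. Also $\fd_{\Q_p(\mu_{p^m})}>m-1-\frac1{p-1}$.

\subsection{Some subgroups}

Put $G:=\SL_2(K)$, $\Pi:=\smat{0&1\\ \varpi&0}$ and $\sh:=\smat{1&0\\0&-1}$. Then $K':=K[\Pi]$ is a ramified quadratic extension of $K$, and $\mathrm M_2(K)=K'\oplus K'\sh$. As $\sh\Pi=-\Pi\sh$, the function $\nu(a+b\sh):=\min(\val a,\val b)$ satisfies $\nu(xy)\ge\nu(x)+\nu(y)$. The lattice $\mathfrak h:=\{x\in\mathfrak{sl}_2(K)\mid\nu(x)>2\}$ has the $\cO_K$-basis
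\[
\sx_0:=p^2\Pi,\qquad \sx_1:=p^2\Pi\sh,\qquad \sx_2:=p^2\varpi\sh ,
\]
and $[\mathfrak h,\mathfrak h]\subseteq p^2\mathfrak h$. So $H:=\exp(\mathfrak h)$ is a uniform open subgroup of $G$. Let $T\subseteq G$ be the group of elements of norm one in $1+\Pi\cO_{K'}$, and let $T_H:=T\cap H=\exp(\cO_K\sx_0)$. We put
\[
\Lambda:=\F\br H,\qquad B:=\F\br{T_H}.
\]
The ring $B$ is a power series ring in $d$ variables.

\begin{lemma}\label{lem:index}
\begin{enumerate}[(i)]
\item We have $[I_1:Z_1H]\le4^dp^{6d}$.
\item There is an open subgroup $T'\cong\Z_p^d$ of $T$ with $[T:T']/[T:T_H]\le 8^dp^{-2d}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We have $I_1=1+\Pi\mathfrak I$, where $\mathfrak I$ is the Iwahori order. The order $\mathfrak A:=\cO_{K'}\oplus\cO_{K'}\sh$ has index $|\cO_K/2|^2\le4^d$ in $\mathfrak I$. So the group $1+p^2\Pi\mathfrak A=(1+p^2\varpi\cO_K)H$ has index at most $4^dp^{8d}$ in $I_1$. It has index $p^{2d}$ in $Z_1H$.

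(ii) The group $1+p^2\Pi\cO_{K'}$ has index $p^{4d}$ in $1+\Pi\cO_{K'}$. The norms of both groups lie between $1+2p^2\varpi\cO_K$ and $1+\varpi\cO_K$. Hence $[T:T_H]\ge p^{4d}/(2^dp^{2d})$. The torsion subgroup of $T$ consists of $p$-power roots of unity in a field of degree $2d$, so its order is at most $4d\le4^d$. Take for $T'$ a complement of it.
\end{proof}

\subsection{Weights and Casimir elements}\label{sec:weights}

Choose an \emph{irrational} number $\theta$ with $\max(0,\frac1{p-1}-\frac1{2e})<\theta<\frac1{p-1}$. Then $\omega(g):=\nu(g-1)-2+\theta$ is a $p$-valuation on $H$, and $\omega([g,g'])>\omega(g)+\omega(g')$ for $g,g'\ne1$. Let $u_1,\dots,u_d$ be the $\Z_p$-basis of $\cO_K$ formed by the elements $[a]\varpi^k$, with $0\le k<e$ and $a$ in an $\F_p$-basis of the residue field. The elements $\exp(u_i\sx_s)$ form an ordered basis of $H$, in which we put those with $s=0$ first. Set
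\[
b_{s,i}:=\exp(u_i\sx_s)-1,\qquad \omega_{s,i}:=\val(u_i)+\nu(\sx_s)-2+\theta .
\]
For $s\in\{1,2\}$, the numbers $\omega_{s,i}-\theta$ take each of the values $\frac k{2e}$, $1\le k\le 2e$, exactly $f$ times. Also $\omega_{0,i}=\omega_{1,i}$. Therefore
\begin{equation}\label{eq:omega}
\frac1{p-1}<\omega_{s,i}<\frac p{p-1},\qquad
\prod_{s\in\{1,2\}}\prod_i\omega_{s,i}>\Big(\frac{(2e)!}{(2e)^{2e}}\Big)^f>8^{-d}.
\end{equation}
Every element of $\cO\br H$ is uniquely a series $\sum a_\alpha b^\alpha$ in ordered monomials. Give $b_{s,i}$ the weight $\omega_{s,i}$. As $\gr H$ is abelian, Lazard's theorem \cite[III.2.3.3]{Laz} shows that
\begin{equation}\label{eq:Lazard}
b^\alpha b^{\alpha'}=b^{\alpha+\alpha'}+\sum_\gamma a_\gamma b^\gamma,\qquad a_\gamma\in\Z_p,\quad \val(a_\gamma)+\wt(b^\gamma)>\wt(b^{\alpha+\alpha'}).
\end{equation}

The Lie algebra $E\otimes_{\Q_p}\mathfrak{sl}_2(K)$ is a product of copies of $\mathfrak{sl}_2(E)$, indexed by the embeddings $\tau\colon K\to E$. Let $\Omega_\tau$ be the Casimir element of the factor $\tau$, normalised to act by $(k+1)^2$ on $\mathrm{Sym}^k$. We view it in the distribution algebra $\mathcal D(H)$ with coefficients in $E$ \cite{ST}, where $u_i\sx_s=\log(1+b_{s,i})$. Let $(u_i^*)$ be the basis dual to $(u_i)$ for the trace form. The $\tau$-component of $x\in\mathfrak{sl}_2(K)$ is $x_\tau=\sum_i\tau(u_i^*)\otimes u_ix$, and $\Omega_\tau=1+\sh_\tau^2+\tau(\varpi)^{-1}(\Pi_\tau^2-(\Pi\sh)_\tau^2)$. Thus
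\begin{equation}\label{eq:Casimir}
\Omega_\tau=1+\xi_0^2-\xi_1^2+\xi_2^2,\qquad \xi_s:=\sum_i\kappa_{s,i}\log(1+b_{s,i}),
\end{equation}
where $\kappa_{0,i}=\kappa_{1,i}=\tau(u_i^*)/(p^2\sqrt{\tau(\varpi)})$ and $\kappa_{2,i}=\tau(u_i^*)/(p^2\tau(\varpi))$.

By \eqref{eq:trace}, the linear form $x\mapsto\Tr_{K/\Q_p}(xy)$ has valuation $\val(y)+\fd_K$. The basis $(u_i)$ is orthogonal for the norm of $K$. Hence so is $(u_i^*)$, and $\val(u_i^*)=-\val(u_i)-\fd_K$. We obtain
\begin{equation}\label{eq:kappa}
\val(\kappa_{s,i})=\theta-2-\fd_K-\omega_{s,i}.
\end{equation}

\subsection{The three hypotheses}\label{sec:hyp}

Let $A$ be a finite product of complete noetherian local $\cO$-algebras with finite residue fields. Let $(\tr,\det)$ be a continuous two-dimensional pseudorepresentation of $\Gal(\overline K/K)$ over $A$, that is, a determinant in the sense of \cite{Che}. Let $\fX$ be the rigid generic fibre of $\operatorname{Spf}A$. The Sen polynomials of the Galois representations attached to the classical points of $\fX$ interpolate to a polynomial over $\cO(\fX)\otimes_{\Q_p}K$ \cite{PQ}. We write $t_\tau\in\cO(\fX)$ for the discriminant of its $\tau$-component. At a classical point, $t_\tau$ is the square of the difference of the two $\tau$-Sen weights.

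Suppose that $A$ acts on a Banach space by operators of norm at most $1$, and that a power of its radical acts by operators of norm at most $|p|$. Then the action extends continuously to $\cO(\fX)$, and factors through the ring of an affinoid subspace. The extension is unique, as $A[1/p]$ is dense in $\cO(\fX)$.

Now let $M$ be a finitely generated $\cO\br H$-module with a commuting $\cO$-linear action of $A$. A power of the radical of $A$ maps $M$ into $(\varpi_E,b_{s,i})M$. So the preceding remark applies to the Banach modules whose inverse limit is $\mathcal D(H)\otimes_{\cO\br H}M$, and $\cO(\fX)$ acts on this space. Let $\pi:=\Mb^\vee$ be the continuous dual of $\Mb$. We consider the following hypotheses.
\begin{enumerate}[(i)]
\item\label{h1} $M$ has no $p$-torsion, and the action of $H$ on $\pi$ extends to a smooth action of $\GL_2(K)/Z_1$ that commutes with $A$.
\item\label{h2} For every $\tau$, we have $\Omega_\tau=t_\tau$ on $\mathcal D(H)\otimes_{\cO\br H}M$.
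\item\label{h3} The number $\dfc(M):=\sum_{i>0}\dim_\F\Ext^i_\Lambda(\Mb,\Lambda)$ is finite.
\end{enumerate}

Finally, we fix a finite extension $L/K$ and an integer $n\ge\fd_L-\fd_K$, and we put
\[
J_L:=\big(\tr(g)-2,\ \det(g)-1\ \big|\ g\in P_L\big)\subseteq A .
\]
Since $P_L$ is a pro-$p$ group, $J_L$ lies in the radical of $A$.

\section{The rank over the ramified torus}\label{sec:rank}

The aim of this section is Theorem \ref{thm:rank}. We keep the notation of Section \ref{sec:hyp}.

\subsection{An estimate for Sen weights}

We begin with a quantitative form of Tate's theorem \cite{Tate} that $\log\chi$ is not a coboundary in $\Cp$.

\begin{lemma}\label{lem:Tate}
Let $y\in\Cp$ and $a\in\mathbb R$, and suppose that $\val(\log\chi(g)-(g-1)y)\ge a$ for all $g\in P_L$. Then $a\le\fd_L+1+\frac4{p-1}$.
\end{lemma}

\begin{proof}
We may assume $y$ algebraic. Let $L^t$ be the maximal tame extension of $L$. All conjugates of $y$ over $L^t(\mu_{p^\infty})$ differ from $y$ by elements of valuation at least $a$. By Ax's theorem \cite{Ax}, there is $y'\in L^t(\mu_{p^\infty})$ with $\val(y-y')\ge a-\frac p{(p-1)^2}\ge a-\frac2{p-1}$.

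Write $\log\chi(P_L)=p^{m_0}\Z_p$, and pick $g\in P_L$ with $\log\chi(g)=p^{m_0}$. Choose a finite tame extension $L_0/L$ and $m>m_0$ such that $y'\in L_1:=L_0(\mu_{p^m})$. Replacing $L_0$ by $L_1\cap L^t$, we may assume that $P_L$ surjects onto $\Gal(L_1/L_0)$. Then $[L_1:L_0]$ divides $2p^{m-m_0}$. The element $p^{m_0}-(g-1)y'$ of $L_1$ has valuation at least $a-\frac2{p-1}$, and its trace to $L_0$ is $[L_1:L_0]\,p^{m_0}$. So \eqref{eq:trace} gives
\[
m+\val(2)\ \ge\ a-\tfrac2{p-1}+\fd_{L_1}-\fd_{L_0}\ \ge\ a-\tfrac2{p-1}+\big(m-1-\tfrac1{p-1}\big)-\fd_L .
\]
It remains to note that $\val(2)\le\frac1{p-1}$.
\end{proof}

For $s>0$ put $\ell(s):=\min_{j\ge0}(p^js-j)$. This is an increasing homeomorphism from $(0,\infty)$ onto $\mathbb R$ that takes rational numbers to rational numbers, and $\val(\log(1+z))\ge\ell(\val z)$ whenever $\val z>0$.

\begin{proposition}\label{prop:Sen}
Let $x$ be a Berkovich point of $\fX$, and let $\delta>0$ be such that $\val_x\ge2\delta$ on $J_L$. Suppose that $\beta:=\frac12\val_x(t_\tau)$ is an irrational real number. Then
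\[
\beta\ge\ell(\delta)-\fd_L-1-\tfrac4{p-1}.
\]
\end{proposition}

\begin{proof}
By continuity of $\ell$ we may assume $\delta$ rational.

\paragraph{Step 1.} We replace the pseudorepresentation by a representation. The Cayley--Hamilton quotient of $A\br{\Gal(\overline K/K)}$ is finite over $A$, and its two-dimensional representations with pseudorepresentation $(\tr,\det)$ form an affine $A$-scheme of finite type \cite[\S3]{WE}. This scheme surjects onto $\operatorname{Spec}A$ \cite[Theorem 2.12]{Che}, so its analytification has a point above $x$. We obtain a reduced affinoid $\operatorname{Sp}\mathcal A\to\fX$, a point $x'$ above $x$, and a continuous representation over $\mathcal A$ with the given pseudorepresentation. The discriminant of its $\tau$-Sen polynomial is the image of $t_\tau$, since this holds at classical points.

Let $\cK$ be the completed algebraic closure of the residue field of $x'$, viewed as a $K$-algebra through $\tau$. It has a countable dense subset. Let $\rho\colon\Gal(\overline K/K)\to\GL_2(\cK)$ be the specialisation at $x'$.

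\paragraph{Step 2.} Let $a\in\cK$ have valuation $\delta$. We show that, after conjugation, $\rho(P_L)\subseteq1+a\mathrm M_2(\cO_\cK)$.

The set $\Sigma:=\{(\rho(g)-1)/a\mid g\in P_L\}$ is compact, so the $\cO_\cK$-module that it spans is generated by finitely many elements $X_1,\dots,X_k$ of $\Sigma$. The hypothesis on $J_L$ shows that $\tr X$, $\det X$ and $\tr(XY)$ lie in $\cO_\cK$ for all $X,Y\in\Sigma$. By the identities
\[
X^2=\tr(X)X-\det X,\qquad XY+YX=\tr(X)Y+\tr(Y)X+\tr(XY)-\tr(X)\tr(Y),
\]
the $\cO_\cK$-algebra generated by $\Sigma$ is spanned by the products $X_{i_1}\cdots X_{i_l}$ with $i_1<\dots<i_l$. It therefore preserves a finitely generated lattice in $\cK^2$, which proves the claim. It follows that $P_L$ also acts trivially modulo $a$ on the standard lattice of the adjoint representation $V:=\mathrm M_2(\cK)$.

\paragraph{Step 3.} We construct an approximate eigenvector for $P_L$. The $\tau$-component $\Theta$ of the Sen operator of $V$ has an eigenvalue $\lambda$ with $\lambda^2=t_\tau(x)$, so $\val\lambda=\beta$. The Newton polygon of $\log(1+z)-\lambda$ provides $z\in\cK$ with
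\[
\log(1+z)=\lambda,\qquad \ell(\val z)=\beta .
\]
In particular $\val z$ is irrational. Put $\eta(g):=(1+z)^{\log\chi(g)}$.

We apply Sen theory over $\mathcal A$ \cite[\S4.1]{BC} and extend scalars to $\cK$. This gives a finite Galois extension $K_1/K$ and a Galois-stable finite projective $\cK\otimes_KK_1$-submodule of $V\widehat\otimes_K\Cp$, whose scalar extension is the whole space, and on which an open subgroup acts by $\exp(\log\chi(g)\Theta)$. An open subgroup then acts by $\eta$ on $\ker(\Theta-\lambda)\ne0$. By Hilbert's Theorem 90 there is a nonzero $w\in V\widehat\otimes_K\Cp$ with $g(w)=\eta(g)w$ for all $g\in\Gal(\overline K/K)$. By Step 2, a coordinate $w_1\in\cK\widehat\otimes_K\Cp$ of $w$ of maximal norm satisfies
\[
\val\big(g(w_1)-\eta(g)w_1\big)\ge\val(w_1)+\delta\qquad(g\in P_L).
\]
Here we use the tensor product norm, and $g$ acts on the factor $\Cp$.

Let $\cK_0$ be the closure of $K[z,z^{-1}]$ in $\cK$. Since $\val z$ is irrational, $\cK_0\widehat\otimes_K\Cp$ is the ring of convergent series $\sum_{k\in\Z}a_kz^k$ with $a_k\in\Cp$, with valuation $\min_k(\val a_k+k\val z)$, and each nonzero series has a unique dominant term. In particular this ring and $\cK_0$ are valued fields. Let $0<\epsilon<\delta$. The Banach space $\cK$ is of countable type over $\cK_0$, so it has a Schauder basis that is orthogonal up to a factor $p^{\epsilon}$ \cite[\S2.7.2]{BGR}. Expand $w_1$ in this basis, and let $u\in\cK_0\widehat\otimes_K\Cp$ be the coefficient of a term of maximal norm. As $\eta$ takes values in $\cK_0$, we get
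\begin{equation}\label{eq:approx}
\val\Big(\frac{g(u)}{\eta(g)u}-1\Big)\ge\delta-\epsilon\qquad(g\in P_L).
\end{equation}

\paragraph{Step 4.} Write $u=bz^k(1+u')$, with $b\in\Cp^\times$ and $\val u'>0$. By \eqref{eq:approx}, $g(b)/b$ is a principal unit for $g\in P_L$, and taking logarithms gives
\[
\val\Big(\log\frac{g(b)}b+(g-1)\log(1+u')-\log\chi(g)\log(1+z)\Big)\ge\ell(\delta-\epsilon).
\]
Choose $j\geq 0$ with $\beta=p^j\val(z)-j$. The term in $z^{p^j}$ of $\log(1+z)$ has valuation $\beta$. Write the term in $z^{p^j}$ of $\log(1+u')$ as $y$ times this term, with $y\in\Cp$. Keeping only the terms in $z^{p^j}$ above, we find
\[
\val\big((g-1)y-\log\chi(g)\big)\ge\ell(\delta-\epsilon)-\beta\qquad(g\in P_L).
\]
Now apply Lemma \ref{lem:Tate} and let $\epsilon$ tend to $0$.
\end{proof}

\subsection{Bounding the rank}

In this subsection we assume hypotheses \ref{h1} and \ref{h2}. Let central variables $Y_1,\dots,Y_m$ act on $M$ through generators of $J_L$. Then $M$ is a finitely generated module over $\cR:=\cO\br H\br{Y_1,\dots,Y_m}$. We give each $Y_i$ the weight
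\[
\Delta:=64\,p^{n-2}.
\]
The weights define a filtration $F^\bullet$ on $\overline\cR$, and $\gr\overline\cR$ is the commutative polynomial ring $\F[b,Y]$, by \eqref{eq:Lazard}. We put $F^a\Mb:=F^a\overline\cR\cdot\Mb$. These filtrations are complete, and their jumps form a closed discrete subset of $\mathbb R_{\ge0}$.

For an integer $j\ge0$, define on $\cR$
\[
\val_j\Big(\sum a_{\alpha,\gamma}b^\alpha Y^\gamma\Big):=\min_{\alpha,\gamma}\big(\val(a_{\alpha,\gamma})+p^{-j}\wt(b^\alpha Y^\gamma)\big).
\]
The inequality in \eqref{eq:Lazard} persists when the weights are divided by $p^j$. So $\val_j$ defines a ring filtration, and $\gr_j\cR=\F[b,Y][\varepsilon]$, where $\varepsilon$ is the symbol of $\varpi_E$. We give $M$ the filtration obtained by multiplying $M$ by that of $\cR$. The next lemma is a variant of a result of \cite[\S5]{Sor}, which goes back to \cite{ST}.

\begin{lemma}\label{lem:gr}
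For $j$ large enough, $\gr_jM=(\gr\Mb)[\varepsilon]$.
\end{lemma}

\begin{proof}
Write $M=\cR^r/\mathcal L$. The filtrations on $M$ and $\Mb$ are the quotient filtrations. As $M$ has no $p$-torsion, $\mathcal L\cap\varpi_E\cR^r=\varpi_E\mathcal L$. Choose $l_1,\dots,l_k\in\mathcal L$ with nonzero reductions whose symbols generate $\gr\overline{\mathcal L}$, and take $j$ such that $p^{-j}\wt(\overline l_i)<\val(\varpi_E)$ for all $i$. Then $l_i$ and $\overline l_i$ have the same symbol.

Let $l\in\mathcal L$. By completeness, $\overline l=\sum\overline a_i\overline l_i$ with $\wt(\overline a_i)+\wt(\overline l_i)\ge\wt(\overline l)\ge p^j\val_j(l)$. Lift each $\overline a_i$ to a series $a_i$ with Teichm\"uller coefficients. Then $l=\sum a_il_i+\varpi_El'$ with $l'\in\mathcal L$, and every term has $\val_j\ge\val_j(l)$. Iterating, we write $l=\sum a_i'l_i$ with $\val_j(a_i')+\val_j(l_i)\ge\val_j(l)$. Hence $\gr_j\mathcal L$ is generated by the symbols of the $l_i$.
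\end{proof}

\begin{proposition}\label{prop:finite}
The module $\gr\Mb/\sum_ib_{0,i}\gr\Mb$ is finitely generated over $\F[Y]$.
\end{proposition}

\begin{proof}
Fix $j$ as in Lemma \ref{lem:gr}. The filtration on $M$ then extends to a norm on $M[1/p]$, and the completion $\widehat M$ has graded module $(\gr\Mb)[\varepsilon^{\pm1}]$. The ring $A$ acts $\cR$-linearly, so it preserves the filtration, and a power of its radical raises the filtration by a fixed positive amount. Thus $\cO(\fX)$ acts continuously on $\widehat M$, as does $\mathcal D(H)$. The natural map $\mathcal D(H)\otimes_{\cO\br H}M\to\widehat M$ is continuous, has dense image, and is linear over both rings. So $\Omega_\tau=t_\tau$ on $\widehat M$.

\paragraph{Step 1.} We compute the symbol of $\Omega_\tau$. By \eqref{eq:omega}, the unique dominant term of $\log(1+b_{s,i})$ for $\val_j$ is $\pm p^{-j}b_{s,i}^{p^j}$, of valuation $\omega_{s,i}-j$. By \eqref{eq:kappa}, all the summands of $\xi_s$ therefore have the same valuation
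\[
\beta:=\theta-2-\fd_K-j ,
\]
which is negative and irrational. So $\Omega_\tau$ has valuation at least $2\beta$ as an operator on $\widehat M$. In degree $2\beta$ it induces on $\gr\widehat M$ the multiplication by
\[
Q_\tau:=\overline\xi_0^{\,2}-\overline\xi_1^{\,2}+\overline\xi_2^{\,2},\qquad
\overline\xi_s:=\sum_i\sigma(p^{-j}\kappa_{s,i})\,b_{s,i}^{p^j},
\]
where $\sigma(a)\in\F^\times\varepsilon^{\Z}$ is the symbol of $a\in E^\times$.

\paragraph{Step 2.} We show that $Q_\tau$ is nilpotent on $\gr\widehat M$. If not, every power $\Omega_\tau^k$ has valuation exactly $2k\beta$, so the spectral radius of $t_\tau$ on $\widehat M$ is $p^{-2\beta}$. The closure of the image of $\cO(\fX)$ in $\End(\widehat M)$ is a nonzero commutative Banach algebra, and the spectral radius is attained at a point of its spectrum \cite[Theorem 1.3.1]{Berk}. This gives a Berkovich point $x$ of $\fX$ with
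\[
\val_x(t_\tau)=2\beta,\qquad \val_x\ge p^{-j}\Delta\ \text{ on }J_L .
\]
We apply Proposition \ref{prop:Sen} with $\delta=32p^{n-2-j}$. For every integer $a$ we have $32p^{a-1}-a\ge\frac5{p-1}$. This is clear if $a\ge0$ or $-a\ge\frac5{p-1}$, and the remaining cases, with $p\le5$ and $-4\le a\le-1$, are immediate. Hence $\ell(\delta)\ge n-1-j+\frac5{p-1}$, and the proposition gives
\[
\beta\ge n-\fd_L-2-j+\tfrac1{p-1}\ge\tfrac1{p-1}-2-\fd_K-j .
\]
This contradicts $\theta<\frac1{p-1}$.

\paragraph{Step 3.} Let $\mathfrak q\subseteq\F[b,Y]$ be a prime in the support of $\gr\Mb/\sum_ib_{0,i}\gr\Mb$. It suffices to show that $\mathfrak q$ contains all the $b_{s,i}$. This is clear for $s=0$. By Step 2, we then have $\overline\xi_1=\pm\overline\xi_2$ in the domain $(\F[b,Y]/\mathfrak q)[\varepsilon^{\pm1}]$. The valuations of $\kappa_{1,i}$ and $\kappa_{2,i'}$ are distinct modulo $\frac1e\Z$, so no power of $\varepsilon$ occurs in both $\overline\xi_1$ and $\overline\xi_2$. Thus both vanish.

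Fix $s\in\{1,2\}$ and $0\le k<e$, and let $i$ run through the $f$ indices with $\val(u_i)=k/e$. Since the $u_i^*$ are orthogonal, after a common rescaling they reduce to an $\F_p$-basis $(a_i)$ of the residue field of $K$. The coefficient of the relevant power of $\varepsilon$ in $\overline\xi_s$ gives $\sum_i\tau(a_i)b_{s,i}^{p^j}\in\mathfrak q$. This holds for every $\tau$, and the matrix $(\tau(a_i))_{\tau,i}$ has rank $f$. Hence $b_{s,i}\in\mathfrak q$.
\end{proof}

\begin{theorem}\label{thm:rank}
Assume \ref{h1} and \ref{h2}. After enlarging $E$, there are $y_1,\dots,y_{2d}\in J_L$ such that $\Mb$ is finitely generated over the power series ring $B\br{y}:=B\br{y_1,\dots,y_{2d}}$, and
\[
\rk_{B\br y}\Mb\le2^{17d}p^{2d(n+1)}\dim_\F\pi^{I_1}.
\]
\end{theorem}

\begin{proof}
Give $N:=\Mb/\sum_ib_{0,i}\Mb$ the quotient filtration, which is complete. The $\Lambda$-module $\Mb$ has $\dim\pi^H$ generators, and $N/F^aN$ is spanned by their multiples by the monomials of weight less than $a$ in the $b_{1,i}$ and $b_{2,i}$. By \eqref{eq:omega},
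\begin{equation}\label{eq:count}
\dim_\F N/F^aN\le\big(8^d+o(1)\big)\frac{a^{2d}}{(2d)!}\dim_\F\pi^H\qquad(a\to\infty).
\end{equation}
By Proposition \ref{prop:finite}, $\gr N$ is finitely generated over $\F[Y]$. By \eqref{eq:count} its Krull dimension is at most $2d$. So, after a finite extension of $\F$, it is finitely generated over $\F[y_1,\dots,y_{2d}]$ for suitable linear combinations $y_i$ of the $Y_i$. Then $N$ is finitely generated over $\F\br y$, and there is a constant $a_0$ such that $F^{k\Delta+a_0}N\subseteq(y)^kN$ for all $k$. Letting $k\to\infty$ in \eqref{eq:count}, we get
\[
\rk_{\F\br y}N\le 8^d\Delta^{2d}\dim_\F\pi^H=2^{15d}p^{2d(n-2)}\dim_\F\pi^H .
\]
By the topological Nakayama lemma $\Mb$ is finitely generated over $B\br y$, and $\rk_{B\br y}\Mb\le\rk_{\F\br y}N$ by semicontinuity. Finally, $\pi|_{I_1}$ embeds in a sum of $\dim\pi^{I_1}$ copies of $C^\infty(I_1/Z_1,\F)$. So $\dim\pi^H\le4^dp^{6d}\dim\pi^{I_1}$ by Lemma \ref{lem:index}(i).
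\end{proof}

\section{Local cohomology and finite length}\label{sec:length}

In this section we turn Theorem \ref{thm:rank} into a bound on a length (Theorem \ref{thm:local}). By a \emph{$G$-module} we mean the dual of an admissible smooth representation of $G=\SL_2(K)$ over $\F$. It is a finitely generated $\Lambda$-module.

\subsection{Local cohomology}

For $p>2$ and representations satisfying the Casimir condition, the following lemma is a consequence of \cite[Theorem 1.1]{Zhao}. We give a different proof, valid for all $p$, in which the torus degenerates to a unipotent group.

\begin{lemma}\label{lem:faithful}
Let $\sigma$ be a smooth representation of $G$ over $\F$. If a nonzero element of $B$ kills $\sigma$, then $G$ acts trivially on $\sigma$.
\end{lemma}

\begin{proof}
Let $x\in\F\br{\cO_K}$ be nonzero, and suppose that its image under $a\mapsto\exp(a\sx_0)$ kills $\sigma$. If $m$ is a multiple of $2[\F:\F_p]$, then $x^{p^m}$ is the image of $x$ under multiplication by $p^m$ on $\cO_K$. Conjugating by $\mathrm{diag}(p^{-m/2},p^{m/2})$, we see that $\phi_m(x)$ kills $\sigma$, where
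\[
\phi_m(a):=\exp\Big(p^2a\smat{0&1\\p^{2m}\varpi&0}\Big).
\]
The homomorphisms $\phi_m$ converge uniformly to $\phi(a):=\smat{1&p^2a\\0&1}$. As $\sigma$ is smooth, $\phi(x)$ kills $\sigma$. So the annihilator of $\sigma$ in $\F\br{\cO_K}$, acting through $\phi$, is a nonzero ideal. It is stable under $(\cO_K^\times)^2$. By \cite[Th\'eor\`eme 1.1]{HMS}, a nonzero ideal of $\F\br{\cO_K}$ that is stable under an open subgroup of $\cO_K^\times$ is open. Hence a nontrivial unipotent element acts trivially on $\sigma$, and its conjugates generate $G$.
\end{proof}

For a $G$-module $Q$ we put
\[
S^i(Q):=\varinjlim_UH^i(U,Q),
\]
where $U$ runs through the compact open subgroups of $G$. These are Kohlhaase's higher smooth duals \cite[\S3]{Koh}. They are smooth representations of $G$, and $S^i(Q)$ is dual to $\Ext_\Lambda^{3d-i}(Q,\Lambda)$. Likewise, $\varinjlim_UH^i(U\cap T,Q)$ is the local cohomology $H^i_\fn(Q)$ at the maximal ideal $\fn$ of $B$. It is unchanged if $T_H$ is replaced by another torsion-free open subgroup of $T$.

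\begin{lemma}\label{lem:compare}
If the $G$-module $Q$ is finitely generated over $B$, then the $T$-equivariant restriction map $S^i(Q)\to H^i_\fn(Q)$ is bijective for all $i$.
\end{lemma}

\begin{proof}
For large $m$, the uniform group $U:=\exp(\cO_K\sx_0+p^m\mathfrak h)$ fixes the finite-dimensional space $(Q^\vee)^{T_H}$. Let $\mathfrak a$ be the maximal ideal of $\Lambda_U:=\F\br U$, so that $\mathfrak aQ=\fn Q$. We use $\mathfrak a$-adic filtrations. The ring $R:=\gr\Lambda_U$ is a commutative polynomial ring, and $R':=\gr B$ is generated by $d$ of its variables. From $\mathfrak aQ=\fn Q$ and commutativity we see that $\gr^0Q$ generates $\gr Q$ over $R'$.

Since $\Lambda_U$ is flat over $B$, the map in question is
\[
\varinjlim_k\Ext^i_{\Lambda_U}(\Lambda_U/\mathfrak a^k,Q)\longrightarrow\varinjlim_k\Ext^i_{\Lambda_U}(\Lambda_U/\Lambda_U\fn^k,Q).
\]
So we must show that $\varinjlim_k\Ext^i_{\Lambda_U}(W_k,Q)=0$ for all $i$, where $W_k:=\mathfrak a^k/\Lambda_U\fn^k$. For the induced filtration, $\gr W_k=R_+^k/R(R'_+)^k$. The graded spaces $E_k^i:=\Ext^i_R(\gr W_k,\gr Q)$ have two properties.
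\begin{enumerate}[(a)]
\item We have $\varinjlim_kE^i_k=0$. Indeed, $R_+$ and $RR'_+$ have the same radical modulo the annihilator of $\gr Q$, so they give the same local cohomology of $\gr Q$.
\item There is $a_0$, independent of $k$, such that $E_k^i$ vanishes in degrees greater than $a_0$. Indeed, $R/R_+^k$ and $R'/(R'_+)^k$ are successive extensions of copies of $\F$ placed in nonnegative degrees, and both $\Ext^*_R(\F,\gr Q)$ and $\Ext^*_{R'}(\F,\gr Q)$ are finite-dimensional.
\end{enumerate}
Compute $\Ext^i_{\Lambda_U}(W_k,Q)$ with filtered free resolutions that lift graded free resolutions of $\gr W_k$, and lift the transition maps to filtered maps of resolutions. Consider a cocycle of filtration degree $a$. By (a), its symbol becomes a coboundary when $k$ increases, so the cocycle becomes cohomologous to one of degree at least $a+1$. After finitely many such steps the degree exceeds $a_0$. By (b) and completeness, the cocycle is then a coboundary.
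\end{proof}

\begin{corollary}\label{cor:Si}
Let $Q$ be a $G$-module that is finitely generated over $B$.
\begin{enumerate}[(i)]
\item For $i\neq d$, the space $S^i(Q)$ is finite-dimensional and $G$ acts trivially on it.
\item The following are equivalent: $Q$ is finite-dimensional; $\rk_BQ=0$; $S^d(Q)$ is finite-dimensional.
\end{enumerate}
\end{corollary}

\begin{proof}
By Lemma \ref{lem:compare} and local duality, $S^i(Q)$ is dual to the finitely generated $B$-module $\Ext_B^{d-i}(Q,B)$. This module is torsion for $i\ne d$, and has the same rank as $Q$ for $i=d$. Apply Lemma \ref{lem:faithful} to $S^i(Q)$ and to $Q^\vee$. A finitely generated $B$-module on which $T_H$ acts trivially is finite-dimensional.
\end{proof}

We also need a fact from commutative algebra. Passing to the square of a parameter is a standard device in the theory of quasi-Buchsbaum modules, cf.\ \cite{Suz}.

\begin{lemma}\label{lem:CA}
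Let $Q$ be a finitely generated module over $\F\br{x_1,\dots,x_d}$, with $d\ge1$, and let $\fn$ be the maximal ideal. If $\fn$ kills $H^i_\fn(Q)$ for $0<i<d$, then $\dim_\F H^1_\fn(Q)[\fn]\le2^{d-1}\rk Q$.
\end{lemma}

\begin{proof}
We may assume $H^0_\fn(Q)=0$. If $d=1$, then $Q$ is free and equality holds. Let $d\ge2$. By local duality $Q$ is locally free on the punctured spectrum, and so it is torsion-free. Put $x:=x_d$. Then $Q':=Q/x^2Q$ has rank $2\rk Q$ over $\F\br{x_1,\dots,x_{d-1}}$, and $H^1_\fn(Q)$ embeds in $H^1_\fn(Q')[\fn]$. By induction it suffices to show that $\fn$ kills $H^i_\fn(Q')$ for $0<i<d-1$.

For such $i$, and for $a\in\{1,2\}$, we have exact sequences
\[
0\to H^i_\fn(Q)\to H^i_\fn(Q/x^aQ)\to H^{i+1}_\fn(Q)\to0 .
\]
The map $x\colon Q/xQ\to Q/x^2Q$ induces a map from the first sequence to the second. It is multiplication by $x$, hence zero, on the left, and it is the identity on the right. So the second sequence splits.
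\end{proof}

\subsection{Finite length}

\begin{proposition}\label{prop:length}
Let $Q$ be a $G$-module that is finitely generated over $B$. Then
\[
\lg_G(Q^\vee)\le 2^{4d}p^{-2d}\rk_BQ+\dim_\F S^0(Q).
\]
\end{proposition}

\begin{proof}
Let $T'$ be as in Lemma \ref{lem:index}(ii), and write $\rk'$ for the rank over $\F\br{T'}$. Comparing ranks over $\F\br{T'\cap T_H}$ gives $\rk'Q\le8^dp^{-2d}\rk_BQ$.

Let $0=Q_0\subsetneq\dots\subsetneq Q_l=Q$ be a chain of $G$-modules. Put $\Gamma_i:=Q_i/Q_{i-1}$ and $s_i:=\dim S^0(Q/Q_i)$. If $\Gamma_i$ is finite-dimensional, then $s_i=s_{i-1}-\dim\Gamma_i\le s_{i-1}-1$. Otherwise $\rk'\Gamma_i\ge1$ by Corollary \ref{cor:Si}(ii), and we use the exact sequence
\[
S^0(Q/Q_{i-1})\to S^0(Q/Q_i)\to S^1(\Gamma_i).
\]
By Corollary \ref{cor:Si}(i), the image of the second map is fixed by $T'$, and Lemma \ref{lem:CA} applies to the $\F\br{T'}$-module $\Gamma_i$. So $s_i\le s_{i-1}+2^{d-1}\rk'\Gamma_i$.

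There are at most $\rk'Q$ indices of the second kind. As $s_l=0$, there are at most $s_0+2^{d-1}\rk'Q$ of the first kind. Hence $l\le2^d\rk'Q+s_0$.
\end{proof}

\begin{theorem}\label{thm:local}
Assume hypotheses \ref{h1}, \ref{h2} and \ref{h3} of Section \ref{sec:hyp}. After enlarging $E$, there are $y_1,\dots,y_{2d}\in J_L$ such that
\[
\lg_{\SL_2(K)}\pi[y_1,\dots,y_{2d}]\le2^{21d}p^{2dn}\dim_\F\pi^{I_1}+4^d\dfc(M).
\]
\end{theorem}

\begin{proof}
Take the $y_i$ of Theorem \ref{thm:rank}. Let $\mathcal C$ be the Koszul complex of $y_1,\dots,y_{2d}$ on $\Mb$, placed in degrees $-2d,\dots,0$, and put $Q_a:=H^{-a}(\mathcal C)$. The $Q_a$ are $G$-modules, finitely generated over $B$, and $Q_0$ is dual to $\pi[y_1,\dots,y_{2d}]$. There are two spectral sequences converging to the hypercohomology $S^*(\mathcal C)$:
\[
{}'E_1^{-a,b}=S^b(\Mb)^{\oplus\binom{2d}a},\qquad {}''E_2^{b,-a}=S^b(Q_a).
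\]
By \ref{h3} we have $\sum_{b<3d}\dim S^b(\Mb)=\dfc(M)$. So the first one shows that $S^i(\mathcal C)$ is finite-dimensional for $i<d$, and that $\dim S^0(\mathcal C)\le4^d\dfc(M)$.

In the second one, all terms with $b\ne d$ are finite-dimensional, by Corollary \ref{cor:Si}(i). For $a>0$, it follows that $S^d(Q_a)$ is finite-dimensional, and hence so is $Q_a$. Then $S^b(Q_a)=0$ whenever $a>0$ and $b>0$, so $S^0(Q_0)=S^0(\mathcal C)$. Moreover, a finite free resolution of $\Mb$ over $B\br y$ gives
\[
\rk_BQ_0=\sum_a(-1)^a\rk_BQ_a=\rk_{B\br y}\Mb .
\]
We conclude by Proposition \ref{prop:length} and Theorem \ref{thm:rank}.
\end{proof}

\section{Global results}\label{sec:global}

Let $F$, $v$, $D$ and $V^v$ be as in the introduction (the \emph{indefinite case}). We also allow $D$ to be ramified at all real places (the \emph{definite case}). Then $X_V$ is the finite set $D^\times\backslash(D\otimes_F\mathbb A_F^\infty)^\times/V$, and $H^0$ replaces $H^1$ in \eqref{eq:H}. Let $q\in\{0,1\}$ be the dimension of $X_V$. If $D=\mathrm M_2(\Q)$ we remove the cusps. This does not change $\Ht$, since the ramification indices at the cusps become divisible by arbitrarily large powers of $p$ in the tower.

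Let $S$ be a finite set of places containing those above $p$, outside which $D$ is split and $V^v$ is maximal. Put $\mathbb T:=\cO[T_w,S_w^{\pm1}\mid w\notin S]$. The centre acts on $\Ht$ through the abelianisation of $\Gal(\overline F/F)$, and we write $\zeta(g)$ for the operator attached to $g$. Thus $\zeta(\Frob_w)=S_w$ for a geometric Frobenius element. In the indefinite case we normalise the canonical models so that the Eichler--Shimura relation \cite[\S10.3]{Car} reads
\begin{equation}\label{eq:ES}
\Frob_w^2-T_w\Frob_w+\mathbf N(w)S_w=0\quad\text{on }\Ht .
\end{equation}
The other usual normalisation differs by a twist by the action of the centre, which does not affect our theorems.

\subsection{Completed homology}

Put $H_m:=H^{p^m}$ and $X_m:=X_{V^vZ_1H_m}$, and in the indefinite case identify $X_m$ with its complex points. Define
\[
M:=\varprojlim_mH_q(X_m,\cO),\qquad \pi:=\varinjlim_mH^q(X_m,\F).
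\]
The groups $Z_1H_m$ are cofinal among the open subgroups containing $Z_1$, so $\pi$ is a smooth representation of $\GL_2(K)/Z_1$.

The map $X_m\to X_0$ is an unramified covering with group $H/H_m$. Indeed, an element of $D^\times$ that gives rise to a fixed point has finite order modulo $F^\times$, whereas $H$ is torsion-free and embeds in $\PGL_2(K)$.

In the indefinite case, strong approximation shows that the set of components of $X_V$ depends only on the reduced norm of $V$. So the number $c'$ of components of $X_m$ is independent of $m$, and $c'\le[Z_1:Z_1^2]\,c\le4^dc$. In the definite case we put $c=c'=0$.

\begin{lemma}\label{lem:homology}
The $\cO\br H$-module $M$ embeds in a free module of finite rank. We have $\Mb^\vee=\pi$ and $\dfc(M)\le2c'$.
\end{lemma}

\begin{proof}
In the definite case $M$ is free of finite rank. In the indefinite case, $X_0$ has the homotopy type of a finite cell complex of dimension at most $2$. This gives a complex $C_2\to C_1\to C_0$ of finite free $\cO\br H$-modules with homology $\varprojlim_mH_*(X_m,\cO)$. Its reduction has homology $\varprojlim_mH_*(X_m,\F)$. We have $H_0(C)=\cO^{c'}$, so $\Mb=H_1(\overline C)=\pi^\vee$. Also $H_2(C)=H_2(\overline C)=0$, because the transition maps on $H_2$ are divisible by $p$.

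Put $Q:=\coker(C_2\to C_1)$, which contains $M$, and write $(-)^*$ for the $\cO\br H$-linear dual. The cokernel of $C_1^*\to C_2^*$ is the inverse limit of the $H^2(X_m,\cO)$ under the trace maps. It is $\cO^{c'}$ if $X_0$ is compact, and zero otherwise. Recall that $\Ext^i_{\cO\br H}(\cO,\cO\br H)$ is $\cO$ for $i=3d$ and zero for $i\neq3d$, and similarly over $\F$. The kernel of $Q\to Q^{**}$ is $\Ext^1(\coker(C_1^*\to C_2^*),\cO\br H)$, which therefore vanishes. So $Q$ embeds in a finite free module.

Finally, $\overline Q$ has projective dimension at most $1$, and $\dim\Ext^1_\Lambda(\overline Q,\Lambda)\le c'$. The exact sequence $0\to\Mb\to\overline Q\to\overline C_0\to\F^{c'}\to0$ now gives $\dfc(M)\le2c'$.
\end{proof}

Let $A$ be the closure of the image of $\mathbb T$ in $\End_{\cO\br H}(M)$. The next proposition follows the density argument of \cite{DPS}. The embedding of Lemma \ref{lem:homology} takes the place of projectivity.

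\begin{proposition}\label{prop:hyp}
There is a continuous two-dimensional pseudorepresentation of $\Gal(\overline F/F)$ over $A$ with $\tr(\Frob_w)=T_w$ and $\det(\Frob_w)=\mathbf N(w)S_w$ for $w\notin S$. With its restriction to $\Gal(\overline K/K)$, the pair $(A,M)$ is as in Section \ref{sec:hyp} and satisfies \ref{h1}, \ref{h2} and \ref{h3}.
\end{proposition}

\begin{proof}
Let $W=\bigotimes_\tau(\mathrm{Sym}^{k_\tau}\otimes\det^{-k_\tau/2})$, with all $k_\tau$ even, be an irreducible algebraic representation of $\PGL_2(K)$ over $E$. We have a Hecke-equivariant isomorphism
\begin{equation}\label{eq:classical}
\Hom_{\cO\br{H_m}}(M,W)\cong H^q(X_m,W).
\end{equation}
This is clear if $q=0$. If $q=1$, it follows from the spectral sequence $\Ext^a_{\cO\br{H_m}}(H_b(C),W)\Rightarrow H^{a+b}(X_m,W)$, because $H^1(H_m,W)=H^2(H_m,W)=0$ by \cite[V.2.4.10]{Laz} and Whitehead's lemmas.

The algebra $\mathbb T$ acts semisimply on \eqref{eq:classical}. Its eigensystems come from Hilbert cusp forms of weight $k_\tau+2$ at $\tau$, from characters if $q=0$ and $W$ is trivial, or from Eisenstein series if $D=\mathrm M_2(\Q)$. In each case there is an attached Galois representation, whose $\tau$-Hodge--Tate weights differ by $k_\tau+1$; see \cite{Ski} for cusp forms.

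The ring $\mathcal D(H)$ is flat over $\cO\br H$ \cite[Theorem 5.2]{ST}. By Lemma \ref{lem:homology}, $M$ and $\mathcal D(H)\otimes_{\cO\br H}M$ therefore embed in some $\mathcal D(H)^r$. Locally polynomial functions on $H\subseteq\PGL_2(K)$ are dense among the locally analytic functions. Consequently, the $\mathcal D(H)$-linear maps
\begin{equation}\label{eq:separate}
\mathcal D(H)\otimes_{\cO\br H}M\longrightarrow\mathrm{Ind}_{H_m}^HW
\end{equation}
attached to the elements of \eqref{eq:classical} are jointly injective as $m$ and $W$ vary.

In particular, the compact ring $A$ embeds in the product of the Hecke algebras of the spaces \eqref{eq:classical}. So the classical pseudorepresentations glue to one over $A$ \cite[Example 2.32]{Che}. The ring $A$ is semilocal, as the kernel of its action on the finite module $M/(\varpi_E,b_{s,i})M$ is topologically nilpotent. Each local factor is a quotient of a universal pseudodeformation ring, so it is noetherian \cite[Proposition 3.7]{Che}.

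The function $t_\tau$ acts on \eqref{eq:classical} by $(k_\tau+1)^2$, and $\Omega_\tau$ acts on $\mathrm{Ind}_{H_m}^HW$ by the same scalar. So every map \eqref{eq:separate} kills the image of $\Omega_\tau-t_\tau$. This proves \ref{h2}. Hypotheses \ref{h1} and \ref{h3} follow from Lemma \ref{lem:homology}.
\end{proof}

\subsection{Finite length}

\begin{theorem}\label{thm:global}
\begin{enumerate}[(i)]
\item For every maximal ideal $\fm$ of $\mathbb T$ we have
\[
\lg_{\SL_2(K)}\Ht[\fm]\le2^{25d}\big(\dim_\F\Ht_\fm^{I_1}+c\big).
\]
The term $c$ can be omitted if $\fm=\fm_{\rb}$ with $\rb$ absolutely irreducible.
\item In the indefinite case, for $L/K$ finite and any integer $n\ge\fd_L-\fd_K$, we have
\[
\lg_{\SL_2(K)}\Ht^{P_L\times Z_1}\le2^{25d}p^{2dn}\big(\dim_\F\Ht^{I_1}+c\big).
\]
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Step 1.} We compare $\pi$ with $\Ht^{Z_1}$. The natural map $\iota\colon\pi\to\Ht^{Z_1}$ is bijective in the definite case. In the indefinite case, for small $V_v$ the map $X_{V^vV_v}\to X_{V^vV_vZ_1}$ is an unramified covering whose group is a quotient of $Z_1$. Let $\overline Z$ be the inverse limit of these groups, and put $\Ht^0:=\varinjlim H^0(X_{V^vV_v},\F)$. The Hochschild--Serre spectral sequence gives a Hecke-equivariant exact sequence
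\begin{equation}\label{eq:HS}
0\to H^1(\overline Z,\Ht^0)\to\pi\xrightarrow{\ \iota\ }\Ht^{Z_1}\to H^2(\overline Z,\Ht^0).
\end{equation}
The group $\overline Z$ has $c'$ orbits on the profinite set of components of the tower. The stabilisers are abelian pro-$p$ groups with at most $d+1$ generators. By Shapiro's lemma,
\[
\dim\ker\iota\le(d+1)c'\le2^dc',\qquad\dim\coker\iota\le\tbinom{d+2}2c'\le4^dc' .
\]
The kernel of $\iota$ is stable under $\mathbb T$, hence under $A$. So $A$ acts on $\iota(\pi)$.

\medskip\noindent\emph{Step 2.} Let $\sigma\subseteq\Ht^{Z_1}$ be a subrepresentation such that $J_L$ kills $\sigma\cap\iota(\pi)$. We bound its length. Let $y_1,\dots,y_{2d}$ be given by Theorem \ref{thm:local}, which applies by Proposition \ref{prop:hyp}. They map $\iota^{-1}(\sigma)$ into $\ker\iota$. Therefore
\[
\lg_G\sigma\le\lg_G\pi[y_1,\dots,y_{2d}]+2d\dim\ker\iota+\dim\coker\iota .
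\]
Since $\dim\pi^{I_1}\le\dim\Ht^{I_1}+\dim\ker\iota$ and $\dfc(M)\le2c'$, we obtain
\begin{equation}\label{eq:final}
\lg_G\sigma\le2^{21d}p^{2dn}\big(\dim\Ht^{I_1}+2^dc'\big)+4^{d+1}c'\le2^{25d}p^{2dn}\big(\dim\Ht^{I_1}+c\big).
\end{equation}
If $\sigma\subseteq\Ht_\fm$, we can use the direct summand $M_\fm$ in place of $M$. Then \eqref{eq:final} holds with $\Ht_\fm^{I_1}$ in place of $\Ht^{I_1}$.

\medskip\noindent\emph{Step 3.} We prove (i). By Chebotarev's theorem the centre acts on $\sigma:=\Ht[\fm]$ through a character, so the pro-$p$ group $Z_1$ acts trivially. The radical of $A$ kills $\sigma\cap\iota(\pi)$, and it contains $J_K$. So Step 2 applies with $L=K$ and $n=0$.

Suppose that we are in the indefinite case and that $\fm=\fm_{\rb}$ with $\rb$ absolutely irreducible. The eigensystems in $H^0$ and $H^2$ of the curves correspond to sums of two characters, so these groups vanish after localisation at $\fm$. By \eqref{eq:HS}, $\iota_\fm$ is bijective. By Hochschild--Serre, $H^1(H,\pi_\fm)=H^2(X_0,\F)_\fm=0$, so $\Mb_\fm$ is free over $\Lambda$ and $\dfc(M_\fm)=0$. All the terms involving $c'$ therefore disappear.

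\medskip\noindent\emph{Step 4.} We prove (ii). By \eqref{eq:ES} and continuity, $g^2-\tr(g)g+\det(g)=0$ on $\iota(\pi)$ for every $g\in\Gal(\overline F/F)$, and $\det(g)=\chi(g)^{-1}\zeta(g)$. Let $g\in P_L$. Then $\chi(g)\equiv1\pmod p$, and $\zeta(g)$ is the action of an element of $Z_1$. So $\det(g)$ acts as $1$ on $\iota(\pi)$. It follows that $\tr(g)-2$ kills every vector of $\iota(\pi)$ fixed by $g$. Hence Step 2 applies to $\sigma:=\Ht^{P_L\times Z_1}$.
\end{proof}

The length over $\GL_2(K)$ is at most the length over $\SL_2(K)$. So the following corollary completes the proofs of Theorems \ref{thm:A} and \ref{thm:B}.

\begin{corollary}\label{cor:global}
Suppose that we are in the indefinite case.
\begin{enumerate}[(i)]
\item For every absolutely irreducible $\rb$, the representation $\pi(V^v)$ of \eqref{eq:pi} has length at most $2^{25d}\dim_\F\Ht_{\fm_{\rb}}^{I_1}$.
\item A $\GL_2(K)$-subrepresentation of $\Ht$ with a central character has finite length if and only if an open subgroup of $P_K$ acts trivially on it.
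\end{enumerate}
\end{corollary}

\begin{proof}
(i) The evaluation map $\rb\otimes\pi(V^v)\to\Ht$ is injective, so it suffices to see that $\fm_{\rb}$ kills $\pi(V^v)$. We recall the well-known argument. Comparing \eqref{eq:ES} with the Cayley--Hamilton identity for $\rb$ gives, for $g=\Frob_w$,
\[
\rb(g)\otimes\big(T_w-\tr\rb(g)\big)=1\otimes\big(\mathbf N(w)S_w-\det\rb(g)\big)\quad\text{on }\rb\otimes\pi(V^v).
\]
If $\rb(g)$ is not scalar, both sides vanish. The elements with nonscalar image generate $\Gal(\overline F/F)$. By Chebotarev's theorem, the characters $\chi^{-1}\zeta$ and $\det\rb$ therefore agree on $\pi(V^v)$. So the right-hand side vanishes for every $w\notin S$, and hence so does the left-hand side.

(ii) The group $Z_1$ acts trivially on a smooth representation with a central character, and every open subgroup of $P_K$ contains some $P_L$. So the condition is sufficient, by Theorem \ref{thm:global}(ii). Conversely, a subrepresentation of finite length is generated by finitely many vectors. These are fixed by an open subgroup of $\Gal(\overline F/F)$, whose action commutes with that of $\GL_2(K)$.
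\end{proof}

\end{document}
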